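\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\pw}{\mathrm{pw}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\EC}{\textsc{Edge Coloring}}
\tikzset{vx/.style={circle,fill,inner sep=1.4pt},
  piv/.style={line width=2.4pt,gray}}

\title{Edge Coloring Is NP-Complete on a Proper Minor-Closed Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the complexity of deciding whether a graph of maximum degree $\Delta$
is $\Delta$-edge-colorable when the input excludes a fixed minor. The problem is
solvable in linear time on graphs of bounded treewidth and is conjectured to be
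polynomial on planar graphs. To the best of our knowledge, it was not known to
be hard on any proper minor-closed class. We prove that it is NP-complete on
simple $K_{19}$-minor-free graphs. In fact, for every fixed $\Delta\ge 9$ it is
NP-complete on graphs that exclude a fixed minor of crossing number one.

The same reduction gives two lower bounds for pathwidth. On multigraphs the
problem is XNLP-hard, so its fixed-parameter tractability on simple graphs is
unlikely to extend to parallel edges. On simple graphs it has no
$2^{o(\pw\log\pw)}n^{O(1)}$-time algorithm unless
$\mathrm{XNLP}\subseteq\mathrm{FPT}$. Our main tool is a gadget that sends a
whole set of colors to one of two destinations, while meeting the rest of the
graph in only three vertices.
\end{abstract}

\section{Introduction}

Edge coloring is one of the oldest problems shared by graph theory and
combinatorial optimization. By Vizing's theorem~\cite{Vizing64}, the edges of a
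simple graph of maximum degree $\Delta$ can be properly colored with $\Delta+1$
colors, so computing the chromatic index comes down to deciding whether $\Delta$
colors suffice. We call this decision problem \EC. It is NP-complete for
$\Delta=3$, as shown by Holyer~\cite{Holyer}, and for every fixed $\Delta\ge3$,
as shown by Leven and Galil~\cite{LG}.

We ask whether this hardness survives the exclusion of a fixed minor. For most
classical problems, such a question is answered by a hardness proof for planar
graphs. For \EC, the planar case is an entry of Johnson's 1985
table~\cite{Johnson} that has remained open~\cite{FMSS}, and the evidence favors
tractability. Simple planar graphs with $\Delta\ge7$ are always
$\Delta$-edge-colorable~\cite{SZ,Vizing65,Zhang}. Moreover, Seymour's exact
conjecture (see~\cite{Survey}) predicts that the chromatic index of a planar
multigraph is its fractional chromatic index rounded up, and the latter is
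computable in polynomial time. Recent preprints~\cite{Rgraphs,TwoExt} prove this
conjecture for planar $r$-graphs, and one of them announces a reduction of the
general case to Gr\"otzsch's conjecture on subcubic graphs.

What is known about other minor-closed classes points the same way. On simple
graphs of bounded treewidth, and hence on every class that excludes a planar
minor, the problem is solvable in polynomial~\cite{Bod} and even linear
time~\cite{ZNN}. The threshold $\Delta\ge7$ extends to $K_5$-minor-free
graphs~\cite{FGW}. In any proper minor-closed class only finitely many values of
$\Delta$ are non-trivial, because simple $d$-degenerate graphs with
$\Delta\ge2d$ are $\Delta$-edge-colorable~\cite{Vizing65}. As far as we know, no
proper minor-closed class has been shown to be hard. Could the problem be
polynomial on all of them?

\subparagraph*{Our results}
We answer this question negatively, unless $\mathrm{P}=\mathrm{NP}$. Let
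$K_2\vee C_N$ be the graph obtained from a cycle of length $N$ by adding two
adjacent vertices that are joined to the whole cycle. It can be drawn with a
single crossing.

\begin{theorem}\label{thm:minor}
For every $\Delta\ge9$ there is an $N$ such that \EC{} is NP-complete on simple
graphs of maximum degree $\Delta$ that have neither $K_2\vee C_N$ nor $K_h$ as a
minor, where $h=\max\{19,\Delta+2\}$. In particular, \EC{} is NP-complete on
simple $K_{19}$-minor-free graphs.
\end{theorem}

Our instances are planar graphs to which pieces of constant size are glued along
at most three vertices each. Algorithms for planar graphs often extend to such
classes. For example, \textsc{Max Cut}~\cite{Kaminski} and counting perfect
matchings~\cite{Curticapean} are polynomial whenever a single-crossing graph is
excluded. Theorem~\ref{thm:minor} shows that the algorithm predicted by
Seymour's conjecture has no such extension, unless $\mathrm{P}=\mathrm{NP}$. It
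does not settle the planar or the bounded-genus case.

We then turn to graphs of bounded width. The linear-time algorithm
of~\cite{ZNN} depends on the input being simple, since only then is large degree
trivial. With parallel edges, the dynamic program of~\cite{Bod} still runs in
polynomial time for each fixed treewidth, and linear time is known for
series-parallel multigraphs~\cite{ZSN}. We show that, under standard
assumptions, the degree of the polynomial has to grow with the width.

\begin{theorem}\label{thm:multi}
\EC{} on multigraphs is XNLP-hard, and hence W$[t]$-hard for every $t$,
parameterized by the width of a given path decomposition.
\end{theorem}

For simple graphs one may assume that $\Delta<2\tw$, so storing the set of
colors used at each vertex of a bag gives parameter dependence $2^{O(\tw^2)}$.
Our last result rules out a single-exponential dependence.

\begin{theorem}\label{thm:simple}
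If \EC{} on simple graphs can be solved in time $2^{o(\pw\log\pw)}n^{O(1)}$,
where $\pw$ is the width of a given path decomposition, then the $\pw$-ETH is
false.
\end{theorem}

The $\pw$-ETH of Lampis and Vasilakis~\cite{LV} asserts that 3-SAT cannot be
solved in time $2^{o(\pw)}n^{O(1)}$ when a path decomposition of the primal
graph of width $\pw$ is given. They prove that it is equivalent to
$\mathrm{XNLP}\not\subseteq\mathrm{FPT}$. None of our results uses the ETH,
whose refutation was recently announced (see~\cite{LV}).

\subparagraph*{Techniques}
The usual route to planar hardness is a crossover gadget, and for edge coloring
none exists. Suppose that the two crossing wires have colors $1$ and $2$. A
planar gadget cannot contain two disjoint $\{1,2\}$-alternating paths joining
the opposite ends, so exchanging the colors along some alternating path breaks a
wire. The same argument applies if non-planar pieces are attached along
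triangles. Our reduction therefore avoids crossings altogether.

We reduce from a problem in which every edge of a graph must be charged to one
of its ends, subject to vertex capacities. A capacity is represented by an odd
cycle with so many parallel edges that only a prescribed number of colors can
leave it twice. An edge is represented by a gadget that forces such repeated
colors at one of its two ends. This gadget naturally has four attachment
vertices, two at each end, which is one too many for a clique-sum with a planar
graph. We merge two of the attachments into a single \emph{pivot} that carries
many colors at once. The pivot can permute these colors freely, so the
non-planar part must move \emph{all} of them to the same end. The gadget that
does this is our \emph{switch}.

Several ingredients are known. Encoding a bit by the equality of two colors, and
synchronizing bits by a cycle of inverters, is due to Holyer~\cite{Holyer} and
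was extended to all degrees by Leven and Galil~\cite{LG}. We give a
self-contained construction of an inverter, because we need an exact description
of its colorings and a width bound independent of $\Delta$. The charging problem
is a variant of weighted orientation, whose hardness is well
understood~\cite{AMO,BCW,EKS,Szeider}, and our reductions to it follow standard
patterns. Pivot vertices of large degree are also used to shrink separators in
the pathwidth lower bounds of Lampis and Lu~\cite{LL}.

\subparagraph*{Other related work}
\EC{} is known to be hard on several hereditary classes~\cite{CE,GLPR}. Closest
to Theorem~\ref{thm:minor} are the hardness of the list and precoloring variants
on planar graphs~\cite{Marx}, and the recent hardness of 3-edge-coloring on
subgraphs of the strong product of two paths~\cite{DKRSU}. In the former, lists
and precolored edges block the color exchanges described above. The latter class
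contains arbitrarily large clique minors. On the positive side, every
2-connected apex cubic graph is 3-edge-colorable~\cite{Apex}. The relation
between chromatic index, treewidth and maximum degree is studied in~\cite{BGL}.

\subparagraph*{Paper organization}
Section~\ref{sec:prelim} fixes notation. We build the switch in
Section~\ref{sec:switch} and the general reduction in
Section~\ref{sec:reduction}. Theorem~\ref{thm:minor} is proved in
Section~\ref{sec:minor}, and Theorems~\ref{thm:multi} and~\ref{thm:simple} in
Section~\ref{sec:width}. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Multigraphs have no loops, and their parallel edges are listed one by one.
Minors and widths refer to the underlying simple graph. We use three standard
facts.
\begin{itemize}
\item A graph of treewidth at most $k$ has no $K_{k+2}$ minor.
\item If two graphs are glued along a clique of at most three vertices, then
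every 4-connected minor of the result is a minor of one of the two graphs.
\item A bipartite multigraph of maximum degree at most $\Delta$ is
$\Delta$-edge-colorable (K\H{o}nig's theorem).
\end{itemize}

Throughout, $\Delta\ge3$, and a \emph{coloring} is a proper edge coloring with
colors from $\Omega=\{1,\dots,\Delta\}$. A \emph{gadget} is a multigraph with
dangling edges, called \emph{ports}, which are colored like ordinary edges.
\emph{Joining} two ports turns them into one edge. A \emph{bundle} is a set of
edges or ports with a common end. We use the same symbol for an edge and its
color, and for a bundle and its set of colors. We write $\oplus$ for symmetric
difference and $\sqcup$ for a union that is asserted to be disjoint, and we omit
the braces around single colors. A pair of ports is \emph{equal} if its two
members have the same color.

A \emph{pivot} consists of two vertices joined by $\Delta-m$ parallel edges,
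each of which has $m$ further edges or ports. These two bundles are the
\emph{sides} of the pivot. A coloring of the sides extends to the pivot if and
only if both sides have the same set of colors.

The following well-known replacement removes parallel edges. For a multigraph
$G$, obtain the simple graph $G^*$ by replacing every edge $vw$ with a new copy
of $K_{\Delta,\Delta}$ minus an edge $v'w'$, together with the edges $vv'$ and
$ww'$.

\begin{lemma}\label{lem:simple}
$G^*$ has a coloring if and only if $G$ does.
\end{lemma}
\begin{proof}
The $2\Delta$ vertices of a copy have degree $\Delta$, so each color covers all
of them. Edges inside the copy cover equally many vertices on its two sides.
Hence a color appears on $vv'$ if and only if it appears on $ww'$. Conversely,
any common color of these two edges extends to the copy: take a coloring of
$K_{\Delta,\Delta}$ in which $v'w'$ has that color.
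\end{proof}

\section{A switch with three terminals}\label{sec:switch}

We first construct an inverter for $\Delta$ colors, and then synchronize several
inverters to obtain the switch.

\subsection{An inverter of bounded width}

An inverter has two pairs of ports and forces exactly one of them to be equal.
To see how we obtain one, read ``$a=b$'' as the statement that $b$ lies in the
set $\{a\}$ of size $1$, and ``$c\ne d$'' as the statement that $d$ lies in the
set $\Omega\setminus c$ of size $\Delta-1$. It then suffices to have a gadget
that preserves membership while increasing the size of the set by one.

For $1\le i\le\Delta-2$, the \emph{step} $S_i$ consists of four pivots, and so
has eight vertices. The sides of the pivots are the two sides of the following
equations:
\begin{align}
X\sqcup r&=X_1\sqcup t,\label{eq:1}\\
X_1\sqcup q&=X_2\sqcup s,\label{eq:2}\\
X_2\sqcup r&=X',\label{eq:3}\\
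b\sqcup s&=b'\sqcup t.\label{eq:4}
\end{align}
Here $X,X_1,X_2$ are bundles of size $i$, the bundle $X'$ has size $i+1$, and
lower-case letters are single edges or ports. A symbol that occurs twice joins
the two vertices at which it occurs. The symbols $X,b,X',b',q$ occur once and
are the ports. In the diagram, gray lines are the parallel edges of the pivots.

\begin{center}
\begin{tikzpicture}[xscale=1.4,every node/.style={font=\small}]
\foreach \i in {1,...,6} \node[vx] (h\i) at (\i,0) {};
\node[vx] (g) at (2,-1) {}; \node[vx] (f) at (4,-1) {};
\draw[piv] (h1)--(h2) (h3)--(h4) (h5)--(h6) (f)--(g);
\draw[double] (h1)--(0.3,0) node[left] {$X$};
\draw[double] (h2)--node[below] {$X_1$} (h3);
\draw[double] (h4)--node[below] {$X_2$} (h5);
\draw[double] (h6)--(6.7,0) node[right] {$X'$};
\draw (h1) .. controls (1.6,1.4) and (4.4,1.4) .. node[above] {$r$} (h5);
\draw (h3)--(3,0.5) node[right] {$q$};
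\draw (h2)--node[left] {$t$} (g);
\draw (h4)--node[left] {$s$} (f);
\draw (g)--(1.4,-1) node[left] {$b'$};
\draw (f)--(4.6,-1) node[right] {$b$};
\end{tikzpicture}
\end{center}

\begin{lemma}\label{lem:step}
A choice of colors $(X,b,X',b',q)$ with $|X|=i$ and $|X'|=i+1$ extends to a
coloring of $S_i$ if and only if
\[
(b\in X\iff b'\in X')\qquad\text{and}\qquad X'\oplus b'=(X\oplus b)\sqcup q .
\]
\end{lemma}
\begin{proof}
The choice extends exactly when \eqref{eq:1}--\eqref{eq:4} have a solution.
Suppose first that they do. Then $r\in\{s,t\}$. Indeed, if $r\ne t$, then
$r\in X_1$ by \eqref{eq:1}, so $r\in X_2\sqcup s$ by \eqref{eq:2}, while
$r\notin X_2$ by \eqref{eq:3}. Equation~\eqref{eq:4} leaves two cases.
\begin{itemize}
\item Suppose that $b=b'$ and $s=t\ne b$. Then $r=s=t$, so $X_1=X$ and
$s\notin X_1$. Now \eqref{eq:2} gives $q=s$ and $X_2=X$. Hence $X'=X\sqcup s$,
and $b\in X$ if and only if $b'\in X'$.
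\item Suppose that $b=t$ and $b'=s\ne b$. By \eqref{eq:1}, we have $b\in X$ if
and only if $r\ne b$, that is, $r=b'$. By \eqref{eq:2} we have $b'\notin X_2$,
so \eqref{eq:3} shows that $b'\in X'$ if and only if $r=b'$.
\end{itemize}
This proves the first condition, which implies $|X'\oplus b'|=|X\oplus b|+1$.
Adding the four equations modulo $2$ gives $X'\oplus b'=X\oplus b\oplus q$, and
the second condition follows.

Conversely, suppose that both conditions hold. We give a solution in each of
three cases.
\begin{itemize}
\item If $b=b'$, then $X'=X\sqcup q$ and $q\ne b$. Take $r=s=t=q$ and
$X_1=X_2=X$.
\item If $b\ne b'$ and $b\in X$, write $X=Y\sqcup b$, so that
$X'=Y\sqcup q\sqcup b'$. Take $t=b$, $r=s=b'$, $X_1=Y\sqcup b'$ and
$X_2=Y\sqcup q$.
\item If $b\ne b'$ and $b\notin X$, then $X'\sqcup b'=X\sqcup b\sqcup q$. Take
$r=t=b$, $s=b'$, $X_1=X$ and $X_2=(X\sqcup q)\setminus b'$.\qedhere
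\end{itemize}
\end{proof}

The \emph{inverter} is built from $S_1,\dots,S_{\Delta-2}$ by joining the ports
$(X',b')$ of each step to the ports $(X,b)$ of the next. Call the remaining
ports $X,b$ of $S_1$ by the names $a,b$, and call the port $b'$ of the last step
$d$. Attach the $\Delta-1$ ports $X'$ of the last step to a new vertex, which
has one further port $c$. Attach the $\Delta-2$ ports $q$ of all steps to
another new vertex, which has a bundle $Z$ of two further ports. The ports
$a,b,c,d,Z$ lie at five vertices, the \emph{port vertices} of the inverter.

\begin{lemma}\label{lem:inverter}
A choice of colors $(a,b,c,d,Z)$ with $|Z|=2$ extends to the inverter if and
only if
\[
\bigl(a=b\text{ and }Z=\{c,d\}\bigr)\qquad\text{or}\qquad
\bigl(c=d\text{ and }Z=\{a,b\}\bigr).
\]
Furthermore, the inverter has a path decomposition in which every bag has at
most $15$ vertices and contains all five port vertices.
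\end{lemma}
\begin{proof}
Let $X^{(i)},b_i,q_i$ be the edges $X,b,q$ of $S_i$, and let
$X^{(\Delta-1)},b_{\Delta-1}$ be the edges $X',b'$ of the last step. In a
coloring we have $X^{(1)}=\{a\}$, $b_1=b$, $X^{(\Delta-1)}=\Omega\setminus c$
and $b_{\Delta-1}=d$. Put $Y_i=X^{(i)}\oplus b_i$. By Lemma~\ref{lem:step}, we
have $a=b$ if and only if $c\ne d$, and $Y_{i+1}=Y_i\sqcup q_i$ for all $i$. If
$a=b$, then $Y_1=\emptyset$ and $Y_{\Delta-1}=\Omega\setminus\{c,d\}$.
Otherwise, $Y_1=\{a,b\}$ and $Y_{\Delta-1}=\Omega$. As $Z$ is the complement of
$\{q_1,\dots,q_{\Delta-2}\}$, the condition is necessary.

Conversely, list $\Omega\setminus Z$ as $q_1,\dots,q_{\Delta-2}$ and put
$Y_i=(a\oplus b)\sqcup\{q_1,\dots,q_{i-1}\}$. Choose $b_i\notin Y_i$ if $a=b$,
and $b_i\in Y_i$ otherwise. In both cases we can take $b_1=b$ and
$b_{\Delta-1}=d$. Then $X^{(i)}=Y_i\oplus b_i$ has size $i$, with
$X^{(1)}=\{a\}$ and $X^{(\Delta-1)}=\Omega\setminus c$. Lemma~\ref{lem:step}
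extends this choice to every step.

For the decomposition, let the $i$-th bag contain the port vertices, the eight
vertices of $S_i$, and the two vertices of $S_{i+1}$ adjacent to $S_i$, if
$S_{i+1}$ exists.
\end{proof}

\subsection{Synchronizing inverters}

By Lemma~\ref{lem:inverter}, the color entering an inverter at $a$ leaves either
through $b$ or through $Z$, and the pair $(c,d)$ controls which of the two
happens. To route $m$ colors in the same direction, we force the control pairs
of $m$ inverters to agree. This takes two auxiliary gadgets. Both start from two
inverters, with ports $a,b,c,d,Z$ and $a',b',c',d',Z'$, in which $c$ is joined
to $c'$ and $d$ to $d'$.

A \emph{link} is obtained by deleting the ports $Z$ and $Z'$. Deleting them
admits no new colorings, since each of the two affected vertices then misses
exactly two colors. By Lemma~\ref{lem:inverter}, a choice of colors for $(a,b)$
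and $(a',b')$ extends to the link if and only if both pairs are equal or both
are unequal.

A \emph{fork} is obtained by instead joining one port of $Z$ to one port of
$Z'$. It has three pairs of ports: $P=(a,b)$, $P'=(a',b')$, and the pair $Q$ of
remaining ports of $Z$ and $Z'$. Lemma~\ref{lem:inverter} gives two properties.
\begin{enumerate}
\item[(F1)] In every coloring, $P$ is equal if and only if $P'$ is. In that case
$Z=\{c,d\}=Z'$, so $Q$ is equal as well.
\item[(F2)] There is a coloring in which all three pairs are equal, and one in
which all three are unequal. For the first, take $a=b=a'=b'=1$ and
$\{c,d\}=\{1,2\}$. For the second, take $P=(1,2)$, $P'=(1,3)$ and $c=d=1$. In
both, give color $1$ to the edge shared by $Z$ and $Z'$.
\end{enumerate}

For $m\ge2$, the \emph{switch} $W_m$ has three \emph{terminal} vertices
$u,y,y'$. For each $j\in\{1,\dots,m\}$ it has an inverter $J_j$ with ports
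$a_j,b_j,c_j,d_j,Z_j$, a fork with pairs $P_j,P'_j,Q_j$, and two links. One link
connects $P_j$ to $(c_j,d_j)$. The other connects $Q_j$ to $P'_{j+1}$, with
indices modulo $m$. Finally, we attach all $a_j$ to $u$, all $Z_j$ to $y$, and
all $b_j$ to $y'$. Denote the resulting bundles at $u,y,y'$ by $U,A,B$,
respectively.

\begin{lemma}\label{lem:switch}
Sets $U,A,B\subseteq\Omega$ of sizes $m,2m,m$ are the color sets at the
terminals in some coloring of $W_m$ if and only if $A=U\sqcup B$ or $B=U$.
\end{lemma}
\begin{proof}
Consider a coloring. If $(c_j,d_j)$ is equal, then by the links and (F1) so are
$P_j$, $Q_j$, $P'_{j+1}$, $P_{j+1}$ and $(c_{j+1},d_{j+1})$. Hence the control
pairs are all equal or all unequal. In the first case $Z_j=\{a_j,b_j\}$ for all
$j$, so $A=U\cup B$, and this union is disjoint because $|A|=2m$. In the second
case $a_j=b_j$ for all $j$, so $B=U$.

Conversely, list $U$ as $a_1,\dots,a_m$. If $A=U\sqcup B$, list $B$ as
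$b_1,\dots,b_m$, and put $Z_j=\{a_j,b_j\}$ and $c_j=d_j=1$. If $B=U$, put
$b_j=a_j$ and partition $A$ into pairs $Z_j=\{c_j,d_j\}$. Either choice extends
to each $J_j$ by Lemma~\ref{lem:inverter}. Color all forks by (F2), with equal
pairs in the first case and unequal pairs in the second. The coloring then
extends to every link.
\end{proof}

\begin{lemma}\label{lem:switchwidth}
Let $W_m^+$ be $W_m$ together with a triangle on its terminals. Then $W_m^+$ has
$O(m\Delta)$ vertices and treewidth at most $17$. It also has a path
decomposition whose bags all contain the terminals and whose width is bounded by
an absolute constant.
\end{lemma}
\begin{proof}
Apart from the terminals, $W_m$ consists of $7m$ inverters. Let $\Gamma$ be the
graph on these inverters in which two are adjacent if an edge joins them. Denote
by $I_j,I'_j$ the inverters of the $j$-th fork that carry $P_j,P'_j$, and by
$L_j,L'_j$ those of the link from $Q_j$ to $P'_{j+1}$, in this order. Then
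$\Gamma$ consists of the cycle $I'_1L_1L'_1\cdots I'_mL_mL'_m$ and, for each
$j$, the node $I_j$ adjacent to $I'_j$ and $L_j$, with a path of three further
nodes hanging from $I_j$. Thus $\Gamma$ has treewidth $2$. It also has a path
decomposition with at most nine nodes per bag: take the seven inverters of index
$j$ together with $I'_{j+1}$ and $I'_1$.

In either decomposition, replace every inverter by its five port vertices and
add the terminals to every bag. This covers all edges that do not lie inside an
inverter. The bags of the tree decomposition now have at most $3\cdot5+3=18$
vertices. For each inverter, attach the decomposition of
Lemma~\ref{lem:inverter} to a bag that contains its port vertices. In the path
decomposition, we instead insert a run of copies of such a bag, and add the
successive bags of the inverter to these copies. We use a separate run for each
inverter.
\end{proof}

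\section{From charging to edge coloring}\label{sec:reduction}

All three theorems go through the following intermediate problem.

\begin{definition}[Charging]
A \emph{charging instance} is a simple bipartite graph $H$ without isolated
vertices, in which every edge has a designated \emph{tail} and \emph{head}. Each
edge $e$ has a positive integer \emph{cost} $w(e,v)$ at each of its ends $v$.
Each vertex has an integer \emph{capacity} $\kappa(v)$ with
$0\le\kappa(v)\le\sum_{e\ni v}w(e,v)$.

A \emph{charging} charges every edge to one or both of its ends. The \emph{load}
of $v$ is the sum of $w(e,v)$ over the edges charged to $v$. A charging is
\emph{feasible} if no load exceeds its capacity, and \emph{exact} if every load
equals its capacity.
\end{definition}

Tails and heads only affect the number of colors that we need. For an edge $e$
with cost $\alpha$ at its tail $v$ and cost $\beta$ at its head $v'$, define
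\[
p(e,v)=3\alpha+2\beta,\qquad p(e,v')=\alpha+2\beta .
\]
The \emph{demand} of a vertex $v$ is $\sum_{e\ni v}p(e,v)-\kappa(v)$.

\begin{proposition}\label{prop:reduction}
Suppose that we are given a charging instance $H$ and an integer $\Delta$ that
is at least the demand of every vertex. In time polynomial in $|V(H)|$ and
$\Delta$ we can construct a multigraph $G$ of maximum degree $\Delta$ such that:
\begin{enumerate}
\item if $G$ has a coloring, then $H$ has a feasible charging;
\item if $H$ has an exact charging, then $G$ has a coloring.
\end{enumerate}
\end{proposition}

We begin with the gadget for a vertex. A color can normally be used $k$ times
inside a set of $2k+1$ vertices, but it loses one use for every two ports on
which it appears. Placing $k\Delta-\kappa$ edges inside the set therefore allows
at most $\kappa$ such losses.

\begin{lemma}\label{lem:vertex}
Let $n_1,\dots,n_{2k}$ be positive integers with sum $p$. Let $\kappa$ satisfy
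$0\le\kappa\le\sum_{i=1}^k\min\{n_{2i-1},n_{2i}\}$ and $p-\kappa\le\Delta$. In
polynomial time we can construct a gadget of maximum degree $\Delta$ on vertices
$x_0,\dots,x_{2k}$, whose edges join cyclically consecutive vertices and which
has a bundle $Y_j$ of $n_j$ ports at each $x_j$ with $j\ge1$, such that:
\begin{enumerate}
\item[(a)] every coloring satisfies
$\sum_{i=1}^k|Y_{2i-1}\cap Y_{2i}|\le\kappa$;
\item[(b)] a coloring of the ports extends to the gadget whenever this sum
equals $\kappa$ and the $k$ sets $Y_{2i-1}\cup Y_{2i}$ are pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_j$ be the matching of the cycle $x_0x_1\cdots x_{2k}$ that misses only
$x_j$. Let $M'_i$ be $M_0$ without the edge $x_{2i-1}x_{2i}$. Choose integers
$0\le c_i\le\min\{n_{2i-1},n_{2i}\}$ with sum $\kappa$. The edge multiset of the
gadget is the sum of the following matchings:
\begin{itemize}
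\item for each $i$, take $c_i$ copies of $M'_i$, and $n_j-c_i$ copies of $M_j$
for each $j\in\{2i-1,2i\}$;
\item take $\Delta-p+\kappa$ copies of $M_0$.
\end{itemize}
These are $\Delta$ matchings with $k\Delta-\kappa$ edges in total. Not counting
ports, $x_j$ has degree $\Delta-n_j$ for $j\ge1$, and $x_0$ has degree
$p-2\kappa$. On an odd cycle the degrees determine the edge multiplicities, so
the gadget does not depend on the choice of the $c_i$.

For (a), consider a color that lies in $Y_{2i-1}\cap Y_{2i}$ for exactly $t$
indices $i$. At most $2k+1-2t$ vertices remain available to it, so it appears on
at most $k-t$ edges of the cycle. Summing over all colors gives
$k\Delta-\kappa\le k\Delta-\sum_i|Y_{2i-1}\cap Y_{2i}|$.

For (b), use the decomposition with $c_i=|Y_{2i-1}\cap Y_{2i}|$. Assign a copy
of $M'_i$ to each color of $Y_{2i-1}\cap Y_{2i}$, and a copy of $M_j$ to each
color that appears only in $Y_j$. Assign a copy of $M_0$ to each of the
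$\Delta-p+\kappa$ colors that appear on no port.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $e$ have cost $\alpha$ at its tail $v$ and cost $\beta$ at its head $v'$,
and put $m=\alpha+\beta$. The demand of $v$ is at least $p(e,v)-\alpha=2m$, so
$\Delta\ge2m\ge4$. The gadget for $e$ is a switch $W_m$ together with a vertex
$\bar u$, which is joined to the terminal $u$ by $\Delta-m$ parallel edges. The
vertex $\bar u$ has two further bundles, $R$ of size $\alpha$ and $R'$ of size
$\beta$. Thus $u$ and $\bar u$ form a pivot that enforces $U=R\sqcup R'$. By
Lemma~\ref{lem:switch}, the possible color sets are exactly those of the
prescribed sizes that satisfy
\begin{equation}\label{eq:edge}
A=R\sqcup R'\sqcup B\qquad\text{or}\qquad B=R\sqcup R'.
\end{equation}
The bundles $A,R$ belong to $v$ and have total size $p(e,v)$. The bundles $B,R'$
belong to $v'$ and have total size $p(e,v')$.

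\begin{center}
\begin{tikzpicture}[xscale=1.3,every node/.style={font=\small}]
\node[vx,label=left:$y$] (y) at (-3,2) {};
\node[vx,label=right:$y'$] (yy) at (3,2) {};
\node[vx,label=left:$z$] (z) at (-3,0) {};
\node[vx,label=right:$z'$] (zz) at (3,0) {};
\node[draw,rounded corners] (W) at (0,2) {$W_m$};
\node[vx,label=right:$u$] (u) at (0,0.9) {};
\node[vx,label=below:$\bar u$] (ub) at (0,0) {};
\draw[double] (y)--node[above] {$A$} (W);
\draw[double] (W)--node[above] {$B$} (yy);
\draw[double] (W)--node[left] {$U$} (u);
\draw[piv] (u)--(ub);
\draw[double] (z)--node[above] {$R$} (ub);
\draw[double] (ub)--node[above] {$R'$} (zz);
\draw[dashed] (y)--node[left] {cycle of $v$} (z);
\draw[dashed] (yy)--node[right] {cycle of $v'$} (zz);
\end{tikzpicture}
\end{center}

For each vertex $v$ of $H$, order its edges as $e_1,\dots,e_k$ and take the
gadget of Lemma~\ref{lem:vertex} with $\kappa=\kappa(v)$. The two bundles of
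$e_i$ that belong to $v$ serve as $Y_{2i-1}$ and $Y_{2i}$, in either order. In
particular, the terminals $y,y'$ of each switch are identified with cycle
vertices. The lemma applies because the smaller of the two bundles has size
$w(e_i,v)$ and the demand of $v$ is at most $\Delta$. This defines $G$. The
argument below works for all choices of these orders, and we will fix them in
the applications.

Suppose that $G$ has a coloring. Charge $e$ to its tail if $R\subseteq A$, and
to its head if $R'\subseteq B$. By \eqref{eq:edge}, every edge is charged. If
$e$ is charged to $v$, then its two bundles at $v$ share $w(e,v)$ colors. Hence
the charging is feasible by Lemma~\ref{lem:vertex}(a).

Now suppose that $H$ has an exact charging. For each edge we choose a set of
\emph{shared} colors, used at both ends, and some \emph{local} colors at each
end. They play the following roles.
\begin{center}
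\begin{tabular}{l|l|l|l|l}
charged to & relation between the bundles & shared & local at tail & local at head\\\hline
tail only & $A=R\sqcup R'\sqcup B$ & $R'\sqcup B$ & $R$ & none\\
head only & $B=R\sqcup R'$, \ $A\cap R=\emptyset$ & $R$ & $A$ & $R'$\\
both ends & $B=R\sqcup R'$, \ $R\subseteq A$ & $R$ & $A\setminus R$ & $R'$
\end{tabular}
\end{center}
Each row satisfies \eqref{eq:edge} and imposes no condition between local colors
at different ends. In each row, the two bundles at an end $v$ have $w(e,v)$
colors in common if $e$ is charged to $v$, and none otherwise. Since the
charging is exact, the total number of shared and local colors required at $v$
equals the demand of $v$, which is at most $\Delta$.

Replace every edge of $H$ by one parallel edge for each shared color it
requires. This bipartite multigraph has maximum degree at most $\Delta$. By
K\H{o}nig's theorem, we can choose the shared colors so that they are all
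distinct at every vertex. At each vertex we then choose distinct local colors
among those not yet used there. The hypotheses of Lemma~\ref{lem:vertex}(b) now
hold at every vertex, and \eqref{eq:edge} holds at every edge. Hence the
coloring extends to $G$.
\end{proof}

\section{NP-hardness on minor-free graphs}\label{sec:minor}

We apply Proposition~\ref{prop:reduction} to a planar instance with costs $1$
and $2$. A variable of capacity $2$ can pay either for its two positive
occurrences or for its one negative occurrence, which costs twice as much. We
start from the following problem.

\begin{theorem}[Dahlhaus et al.~\cite{DJPSY}]\label{thm:planarsat}
Satisfiability is NP-complete for CNF formulas with a planar incidence graph in
which every clause has two or three literals and every variable occurs in
exactly three clauses, twice positively and once negatively.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
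Membership in NP is clear. Let $\varphi$ be a formula as in
Theorem~\ref{thm:planarsat}. Obtain $H$ from its incidence graph by replacing
each edge between a variable $x$ and a clause $C$ with a path $x,o,o',C$. Then
$H$ is planar and bipartite. Set $\kappa(x)=2$, $\kappa(o)=\kappa(o')=1$ and
$\kappa(C)=|C|-1$. All costs are $1$, except that $w(xo,x)=2$ when the
occurrence is negative. The tail of $xo$ is $o$, and the tail of both $oo'$ and
$o'C$ is $o'$.

An edge with unit costs has $p=5$ at its tail and $p=3$ at its head. For the
exceptional edges these values are $7$ and $5$. The demands of $x,o,o',C$ are
therefore at most
\[
3+3+5-2,\qquad 7+3-1,\qquad 5+5-1,\qquad 3|C|-(|C|-1),
\]
respectively. All of them are at most $9$, so Proposition~\ref{prop:reduction}
gives a multigraph $G$ for every $\Delta\ge9$. We output $G^*$.

\smallskip\noindent\textbf{Correctness.}
Suppose that $\varphi$ has a satisfying assignment. On the path of a true
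literal, charge each edge to its end closer to $x$. On the path of a false
literal, charge each edge to its end closer to $C$. Every vertex of type $x$,
$o$ or $o'$ now has load equal to its capacity. For all but one of the true
literals of each clause $C$, charge $o'C$ also to $C$. The resulting charging is
exact, so $G$ has a coloring.

Conversely, if $G$ has a coloring, then there is a feasible charging. Every
clause $C$ has an edge $o'C$ that is not charged to $C$, and is therefore
charged to $o'$. The capacities of $o'$ and $o$ then force $oo'$ to be charged
to $o$, and $xo$ to be charged to $x$. Select the literal of this path. Since
$\kappa(x)=2$, no variable has both a negative and a positive occurrence
selected. Setting the selected literals to true satisfies $\varphi$. By
Lemma~\ref{lem:simple}, $G^*$ has a coloring if and only if $\varphi$ is
satisfiable.

\smallskip\noindent\textbf{Excluded minors.}
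Take a plane drawing of $H$, and thicken its vertices into discs and its edges
into bands. Order the edges at each vertex according to the drawing. Draw the
cycle of the vertex along the boundary of its disc, so that the band of $e_i$
meets the disc in the segment $x_{2i-1}x_{2i}$. For each band, let $y,y'$ be the
two ends of one of its long sides, and let $z,z'$ be the two ends of the other.
Attach $A,B$ at $y,y'$ and $R,R'$ at $z,z'$, as in the diagram above. The
triangle $uyy'$ and the edges $u\bar u$, $\bar uz$, $\bar uz'$ can be drawn
inside the band without crossings. Let $G_0$ be the resulting planar graph.

The underlying graph of $G$ is a subgraph of the graph obtained by gluing a copy
of $W_2^+$ or $W_3^+$ to $G_0$ along each triangle $uyy'$. To obtain a
supergraph of $G^*$, we further glue one piece along the two ends of each edge
$vw$ of $G$. This piece consists of the replacement of $vw$ together with $vw$
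itself. It is a subdivision of $K_{\Delta,\Delta}$, with $2\Delta+2$ vertices
and treewidth $\Delta$.

All gluings are along cliques of size at most three. Hence every 4-connected
non-planar minor of $G^*$ is a minor of one of the pieces. By
Lemma~\ref{lem:switchwidth}, the pieces have treewidth at most
$\max\{17,\Delta\}$, which excludes $K_h$. They also have $O(\Delta)$ vertices.
This excludes $K_2\vee C_N$, which is 4-connected and non-planar, for some $N$
that depends only on $\Delta$.
\end{proof}

Before parallel edges are removed, the multigraph $G$ is $K_{19}$-minor-free for
every $\Delta\ge9$. For simple graphs the excluded clique has to grow with
$\Delta$, by the theorem of Vizing on degenerate graphs quoted in the
introduction.

\section{Lower bounds parameterized by pathwidth}\label{sec:width}

A vertex gadget records a load that can be of order $\Delta$, and yet its cycle
can be swept while keeping only two vertices in the bag. This is why the
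reduction preserves pathwidth up to a constant factor.

\begin{lemma}\label{lem:pw}
Given a path decomposition of $H$ of width $k$, we can carry out
Proposition~\ref{prop:reduction} so as to also obtain path decompositions of $G$
and $G^*$ of width at most $2k+O(1)$ and $2k+2\Delta+O(1)$, respectively.
\end{lemma}
\begin{proof}
By duplicating bags, assign to every edge of $H$ its own bag containing both of
its ends. Order the edges at each vertex according to these bags, and scan the
decomposition from left to right. While $v$ is in the current bag, keep the
vertices $x_0$ and $x_{2i}$ of its cycle, where $i$ is the number of edges at
$v$ processed so far.

To process an edge, introduce $x_{2i+1},x_{2i+2}$ at each of its two ends, as
well as its vertex $\bar u$. Then run through the path decomposition of its
switch from Lemma~\ref{lem:switchwidth}. Finally, forget $u$, $\bar u$ and the
cycle vertices that no longer need to be kept. This covers all edges of $G$,
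using $O(1)$ vertices in addition to the at most $2(k+1)$ that are kept.

For $G^*$ and each edge of $G$, insert a copy of a bag that contains both of its
ends, and add the $2\Delta$ new vertices to this copy.
\end{proof}

In \textsc{Target Outdegree Orientation} we are given a simple graph with
positive integer edge weights and an integer target for each vertex, all in
unary. The question is whether some orientation gives each vertex a total
outgoing weight equal to its target. This problem is XNLP-complete parameterized
by the width of a given path decomposition~\cite{BCW}.

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
We give a polynomial-time parameterized reduction from \textsc{Target Outdegree
Orientation}. We may assume that every target lies between $0$ and the weighted
degree of its vertex, and that the targets sum to the total edge weight, since
otherwise the answer is no. Delete isolated vertices, and use the targets as
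capacities. Subdivide each edge of weight $w$ by a vertex of capacity $w$, and
give both new edges cost $w$ at both ends. Choose tails arbitrarily. This is a
charging instance $H$, and the width of the decomposition grows by at most one.

An orientation that meets the targets gives an exact charging: for an edge
directed out of $v$, charge the half at $v$ to $v$ and the other half to the
subdivision vertex. Conversely, in a feasible charging at least one half of each
original edge is charged to an original vertex. Direct the edge out of such a
vertex. No outgoing weight then exceeds its target, and since the totals agree,
all targets are met.

Let $\Delta$ be the maximum demand, which is polynomial in the input size.
Proposition~\ref{prop:reduction} and Lemma~\ref{lem:pw} complete the reduction.
\end{proof}

For simple graphs we pay an additive $2\Delta$ in the width, so $\Delta$ must
remain small. We take $\Delta$ to be a fractional power of the width, which
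still lets each vertex of a bag carry a logarithmic number of bits. Related
bounds for orientation problems appear in~\cite{LV}. We give a direct reduction,
since we need to control the demands.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $\varphi$ be a 3-CNF formula with a path decomposition of its primal graph
of width $k$. We may assume that $k\ge256$ and that no clause is empty. Assign
each variable to one of $k+1$ \emph{slots}, so that variables sharing a bag have
different slots. Scanning the decomposition gives a sequence of
\emph{operations} on a memory with one bit per slot. When a variable is
introduced, we overwrite its slot with an arbitrary bit. Each clause is tested
at some time when all of its variables are present. The formula is satisfiable
if and only if some execution, from an arbitrary initial memory, passes all
tests.

Put $\ell=\lfloor(\log_2k)/8\rfloor$ and $M=2^\ell$. Group the slots into
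$g=\lceil(k+1)/\ell\rceil$ \emph{registers} of $\ell$ bits, padding the last
one, and identify the contents of a register with a value in $\{1,\dots,M\}$.
For each register, create a \emph{wire} between every two consecutive operations
that access it. The value of the wire stands for the contents of the register
between these operations.

An operation $o$ accesses at most three registers, and so has $d_o\le6$ wires.
Let $T_o$ be the set of tuples of values on these wires that are consistent with
a successful execution of $o$. Then $1\le|T_o|\le M^6$, and operations without
wires can be discarded. The formula is satisfiable if and only if the wires can
be given values such that every operation $o$ sees a tuple of $T_o$.

\smallskip\noindent\textbf{Construction.}
We build $H$ as follows. Each edge has the same cost at both ends, and tails are
arbitrary.
\begin{itemize}
\item Each wire $f$ gives two vertices $f^+,f^-$ of capacity $M+1$.
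\item For each operation $o$, put $\lambda_o=d_o(M+1)$. Create a vertex $s_o$ of
capacity $\lambda_o(|T_o|-1)$. For each $\tau\in T_o$, create a vertex
$t_{o,\tau}$ of capacity $\lambda_o$, joined to $s_o$ by an edge of cost
$\lambda_o$.
\item Let $f$ be a wire of $o$ that has value $x$ in $\tau$. Join $t_{o,\tau}$
to $f^+$ and $f^-$. The costs are $x$ and $M+1-x$, respectively, if $o$ is the
earlier operation of $f$. They are $M+1-x$ and $x$ if $o$ is the later one.
\end{itemize}
The graph is bipartite, with the vertices $t_{o,\tau}$ forming one side.

\smallskip\noindent\textbf{Correctness.}
Suppose that suitable wire values exist. If $\tau$ is the tuple seen by $o$,
charge $s_ot_{o,\tau}$ to $t_{o,\tau}$, and charge the other edges of
$t_{o,\tau}$ to the wire vertices. For every other $\tau\in T_o$, charge
$s_ot_{o,\tau}$ to $s_o$, and charge the remaining edges of $t_{o,\tau}$, whose
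costs sum to $\lambda_o$, to $t_{o,\tau}$. This charging is exact. In
particular, if some capacity exceeds the total cost at its vertex, then
$\varphi$ is unsatisfiable and we reject. Otherwise $H$ is a charging instance.

Conversely, in a feasible charging each operation $o$ has a tuple $\tau$ for
which $s_ot_{o,\tau}$ is not charged to $s_o$. Select one such tuple. This edge
uses the entire capacity of $t_{o,\tau}$, so all other edges of $t_{o,\tau}$ are
charged to wire vertices. Let $x$ and $x'$ be the values that the selected
tuples of the earlier and the later operation give to a wire $f$. The capacity
of $f^+$ yields $x+(M+1-x')\le M+1$, that is, $x\le x'$. The capacity of $f^-$
yields $x'\le x$. Hence the selected tuples agree on every wire, and $\varphi$
is satisfiable.

\smallskip\noindent\textbf{Width.}
Process the operations in order. At operation $o$, keep $s_o$ and the vertices
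of all wires that start, end or pass at $o$, of which there are at most $g+3$.
Introduce and forget the vertices $t_{o,\tau}$ one at a time. This is a path
decomposition of $H$ of width $2g+O(1)$.

The total cost at each vertex is $O(M^7)$, and a demand is at most five times
this total. We can thus take $\Delta=O(M^7)=O(k^{7/8})$. By
Proposition~\ref{prop:reduction} and Lemmas~\ref{lem:simple} and~\ref{lem:pw},
we obtain in polynomial time a simple graph $G^*$ that has a coloring if and
only if $\varphi$ is satisfiable. It comes with a path decomposition of width at
most $4g+2\Delta+O(1)=O(k/\log k)$. The assumed algorithm would therefore decide
$\varphi$ in time $2^{o(k)}|\varphi|^{O(1)}$, refuting the $\pw$-ETH.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that excluding a minor, even one of crossing number one, does not
make \EC{} tractable. The same reduction shows that the problem is XNLP-hard for
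the pathwidth of multigraphs, and that under the $\pw$-ETH it needs a
superexponential dependence on the pathwidth of simple graphs.

The planar and bounded-genus cases remain open, since our instances contain an
unbounded number of non-planar pieces. We do not expect the constants $9$ and
$19$ to be optimal. It would be particularly interesting to know whether
3-edge-colorability is polynomial on every proper minor-closed class, and
whether hardness already occurs for $K_5$-minor-free or $K_6$-minor-free
multigraphs. Finally, for simple graphs a gap remains between our lower bound
and the $2^{O(\tw^2)}n^{O(1)}$ algorithm.

\end{document}
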